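# Étale uniformization by the $p$-adic open ball, rational curves in the special fibre and flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gross–Hopkins period map is a surjective étale morphism, and even an étale covering, from the $p$-adic open unit ball to projective space. We prove that a smooth projective variety with good reduction is the image of the open ball under an étale morphism if and only if its special fibre is rationally chain connected. Some K3 surfaces and some surfaces of general type are therefore such images. So is every smooth projective rationally connected variety, whatever its reduction. We also prove that every flag variety has an étale covering by the open ball, and that no variety of positive Kodaira dimension has one.

## Introduction

Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$, with residue field $k$. Let $\mathring{\mathbb B}^d$ be the open unit ball (polydisc) of dimension $d$ over $C$, in the sense of Berkovich. The aim of this article is to find out which projective varieties this ball uniformizes.

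The model is the period map of Lubin–Tate space,
$$\breve\pi:\mathring{\mathbb B}^{n-1}\longrightarrow \mathbb P^{n-1}.$$
Gross and Hopkins [HG] proved that it is étale and surjective. It is moreover an *étale covering* in the sense of de Jong [dJ]: every point of the target has an open neighbourhood whose preimage is a disjoint union of finite étale covers. Continuing work of Yu [Yu], Fargues [Fa] described its geometry by means of the building of $\mathrm{PGL}_n$. The ball is cut into domains indexed by chambers, and each of them maps onto $\mathbb P^{n-1}$.

These results rest on isogenies of one-dimensional formal groups, and Rapoport [Ra] showed that essentially no other period map is surjective. We shall see that the existence of such a uniformization is nevertheless a general phenomenon, governed by rational curves.

**Theorem A.** *Let $X$ be a smooth connected projective variety of dimension $d\ge1$ over $C$.*

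1. *Suppose that $X$ is the generic fibre of a smooth projective $\mathcal O_C$-scheme, with special fibre $X_k$. The following are equivalent:*
   - *(i) there is a surjective étale morphism $\mathring{\mathbb B}^d\to X$;*
   - *(ii) there is a surjective morphism $\mathring{\mathbb B}^N\to X$ for some $N$;*
   - *(iii) $X_k$ is rationally chain connected.*
2. *If $X$ is rationally connected, for instance Fano, then (i) holds with no hypothesis on the reduction.*

A surjective étale morphism need not be a covering. For coverings we prove the following.

**Theorem B.** *Every flag variety of dimension $d$ over $C$ has an étale covering by $\mathring{\mathbb B}^d$.*

**Theorem C.** *A smooth connected projective variety over $C$ which has an étale covering by the open ball has Kodaira dimension at most $0$.*

The Fermat surface $x_0^n+x_1^n+x_2^n+x_3^n=0$, with $p\nmid n$, illustrates all three statements.

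- For $n=1,2$ it is a flag variety, and $\mathring{\mathbb B}^2$ covers it.
- For $n=3$ it is rational, hence an étale image of $\mathring{\mathbb B}^2$.
- For $n\ge4$ it is not uniruled over $C$. It is an étale image of $\mathring{\mathbb B}^2$ exactly when $-1$ is a power of $p$ modulo $n$.
- For $n\geq5$ such a surjection is never a covering.

The article is organized as follows.

- Section 1 introduces a form of surjectivity which survives small perturbations.
- Section 2 shows that any morphism from the closed ball becomes étale after composition with a lift of Frobenius and a small perturbation.
- Section 3 contains the main construction. Starting from a constant map, we insert chains of rational curves along hypersurfaces of the ball until the whole variety is reached. The curves need not be free and the characteristic is arbitrary.
- Section 4 applies this to $X_k$ over a field of characteristic $p$ and carries the result over to $C$. This proves Theorem A.
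- Section 5 constructs coverings of flag varieties by infinite products of unipotent matrices.
- Section 6 proves Theorem C by a maximum principle, and Section 7 treats examples.
- Two appendices contain the algebraic lemmas that we use.

Over the complex numbers every connected manifold is the image of a polydisc under a local biholomorphism [FS], so the dichotomy in Theorem A has no counterpart there. A closer complex relative is the Oka property of rationally connected manifolds [DGX], which we do not use. The easy implication (ii) $\Rightarrow$ (iii) rests on the known link between analytic discs and rational curves in the reduction; see Cherry [Ch].

Several of our tools adapt known ideas. Producing étale maps with $p$-th powers goes back to Abhyankar; see [Ke], [Ac]. Section 3 is inspired by the smoothing of combs [KMM], with the Tougeron–Elkik lemma [El] in place of the vanishing of obstructions. Section 4 uses Fontaine's tilting construction, in the spirit of [Sc]. The products of Section 5 imitate the Frobenius product formulas for $\breve\pi$.

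Theorems B and C fall short of a classification of coverings. In particular we do not know whether every rationally connected variety has an étale covering by the ball.

## 1. Points stably reached by a morphism

### 1.1. Notation

Let $K$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value. We shall need both $K=C$ and fields of characteristic $p$. Affinoid domains are strict, and we identify varieties with their analytifications.

Fix a smooth connected projective variety $X\subset\mathbb P^m_K$ of dimension $d\ge1$. It is cut out scheme-theoretically by a finite family $F$ of homogeneous polynomials with coefficients in $\mathcal O_K$. Write $\mathbb B$, $\mathring{\mathbb B}$ and $\mathbb B(r)$ for the closed unit ball, the open unit ball and the closed ball of radius $r$, all of dimension $d$. Put
$$A=K\langle z_1,\dots,z_d\rangle,\qquad A^\circ=\mathcal O_K\langle z_1,\dots,z_d\rangle,$$
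with the Gauss norm.

A *solution* is a vector $f\in A^{m+1}$ such that $F(f)=0$ and the coordinates of $f$ have no common zero. Since $A$ is factorial, morphisms $\mathbb B\to X$ are solutions up to units. We call $f$ *unramified* if its differential is everywhere invertible. Equivalently, the matrix $(f,\partial_1f,\dots,\partial_df)$ has a left inverse over $A$. The restriction of $f$ to $\mathring{\mathbb B}$ is then étale.

We use the distance
$$\operatorname{dist}(x,y)=\frac{\max_{i,j}|x_iy_j-x_jy_i|}{\max_i|x_i|\,\max_j|y_j|}.$$
It is an ultrametric on $X(K')$ for every valued extension $K'$, and a continuous function on $X\times X$. By the Gerritzen–Grauert theorem [BGR, 7.3.5], an affinoid domain $U\subset X$ is a finite union of rational domains in the standard charts. Hence there is $\varepsilon>0$ such that, for points over any extension,
$$x\in U,\quad \operatorname{dist}(x,y)\le\varepsilon\quad\Longrightarrow\quad y\in U. \tag{1}$$
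The same holds for affinoid domains of $\mathbb B$.

The variety $X$ is *rationally chain connected* if, over every algebraically closed extension, any two of its points are joined by a chain of rational curves. Such a variety is uniruled. Unirational varieties and rationally connected varieties are rationally chain connected [Ko, IV.3].

### 1.2. The open set $\Omega(g)$

Let $Y$ be a separated smooth analytic space, without boundary and of pure dimension $d$. Let $g:Y\to X$ be a morphism.

**Definition 1.1.** We write $\Omega(g)$ for the set of $x\in X$ whose fibre $g^{-1}(x)$ has an isolated point. A *good pair* for $g$ consists of an affinoid domain $V\subset Y$ and a connected affinoid domain $U\subset X$, such that $V\cap g^{-1}(U)$ is non-empty and lies in the topological interior of $V$.

For a morphism $g:\mathbb B\to X$, the notation $\Omega(g)$ always refers to its restriction to $\mathring{\mathbb B}$.

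**Lemma 1.2.** *If $(V,U)$ is a good pair, then $V\cap g^{-1}(U)\to U$ is finite and surjective. In particular $U\subset\Omega(g)$.*

*Proof.* Since $X$ is separated, $V'=V\cap g^{-1}(U)$ is an affinoid domain. The morphism $V'\to U$ is a base change of $\operatorname{int}(V)\to X$, so it has no boundary. It is therefore finite [Be, 2.5.13]. Its image is Zariski closed of dimension $d$, and $U$ is irreducible of dimension $d$. Thus the fibre of each point of $U$ meets the open set $\operatorname{int}(V)$ in a non-empty finite set. ∎

**Proposition 1.3.** *The set $\Omega(g)$ is open. Let $T\subset\Omega(g)$ be compact. There are finitely many good pairs $(V_i,U_i)$ with $T\subset\bigcup U_i$. Moreover $T\subset\Omega(g')$ for every $g':Y\to X$ close enough to $g$ on $\bigcup V_i$.*

*Proof.* Let $y$ be isolated in $g^{-1}(x)$. Choose an affinoid neighbourhood $V$ of $y$ which meets this fibre only at $y$. The compact set $g(V\smallsetminus\operatorname{int}V)$ misses $x$, so it misses a connected affinoid neighbourhood $U$ of $x$. Then $(V,U)$ is a good pair. This gives the first two assertions.

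By (1), we have $V_i\cap g'^{-1}(U_i)=V_i\cap g^{-1}(U_i)$ when $g'$ is close to $g$ on $V_i$. So the pairs remain good for $g'$. ∎

The definition also shows that $\Omega(g\circ j)\subset\Omega(g)$ if $j$ is étale, because $j$ is then open. Likewise $\Omega(g)\subset\Omega(g\circ\varphi)$ if $\varphi$ is finite and surjective.

## 2. Removing ramification with Frobenius

In this section $K=C$. For a power $q$ of $p$, write $z^q=(z_1^q,\dots,z_d^q)$. Here and below, $h$ and $\kappa$ are the constants attached to $F$ by Lemma A.1.

**Proposition 2.1.** *Let $g:\mathbb B\to X$ be a morphism and let $\varepsilon>0$. There are a power $q$ of $p$ and an unramified morphism $f:\mathbb B\to X$ such that $\operatorname{dist}(f(z),g(z^q))\le\varepsilon$ on $\mathbb B$.*

*Proof.* Represent $g$ by a solution with coordinates in $A^\circ$. The ideal of $A^\circ$ which they generate contains a non-zero constant $t$. Put $\tau=\kappa t^h$.

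The Jacobian matrix of $F$ at $g$ has constant rank. Its kernel $E$ is thus a direct summand of $A^{m+1}$ of rank $d+1$, and $g\in E$. The quotient $E/Ag$ is projective of rank $d$. It is free, since finitely generated projective modules over a Tate algebra are free [Lü]. Choose $e_1,\dots,e_d\in E$, with coordinates in $A^\circ$, lifting a basis. The matrix $M=(g,e_1,\dots,e_d)$ has a left inverse $L$.

Take $\eta\in C^\times$ with $|\eta|<|\tau|$, and then $q$ with $|q|\le|\eta|^2$. Put
$$g'(z)=g(z^q)+\eta\sum_i z_i\,e_i(z^q).$$
Taylor's formula gives $F(g')\equiv0 \bmod \eta^2$. As $|\eta|<|t|$, the ideal generated by the coordinates of $g'$ still contains $t$. Lemma A.1 gives a solution $f\equiv g' \bmod \eta^2/\tau$.

Derivatives of elements of $A^\circ$ evaluated at $z^q$ are divisible by $q$. Therefore
$$(f,\eta^{-1}\partial_1f,\dots,\eta^{-1}\partial_df)\equiv M(z^q)\mod \eta/\tau .$$
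If $|\eta/\tau|\,\|L\|<1$, the left side has a left inverse, so $f$ is unramified. Finally $f(z)$ and $g(z^q)$ are at distance at most $|\eta/t|$, which is at most $\varepsilon$ for small $\eta$. ∎

**Corollary 2.2.** *If some $g:\mathbb B\to X$ satisfies $\Omega(g)=X$, there is a surjective étale morphism $\mathring{\mathbb B}\to X$.*

*Proof.* Choose finitely many good pairs $(V_i,U_i)$ with $V_i\subset\mathring{\mathbb B}$ and $X=\bigcup U_i$. Take $\varepsilon$ satisfying (1) for all the $U_i$, and take $q$ and $f$ as in the proposition. The map $\varphi(z)=z^q$ is a finite surjection of $\mathring{\mathbb B}$ to itself, and $f^{-1}(U_i)=\varphi^{-1}g^{-1}(U_i)$. Hence $(\varphi^{-1}V_i,U_i)$ is a good pair for $f$. Apply Lemma 1.2. ∎

## 3. Attaching rational curves along a hypersurface

The field $K$ is again arbitrary.

### 3.1. One curve

**Definition 3.1.** Let $R$ be a $K$-algebra. A *curve over $R$* is a vector $c\in R[u,v]^{m+1}$, homogeneous of some degree $e$, such that $F(c)=0$ and the ideal generated by its coordinates contains a power of $(u,v)$. It runs *from* $c(1,0)$ *to* $c(0,1)$. A *chain* is a finite sequence of curves, each starting at the vector where the preceding one ends.

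Let $P,Q\in A$ generate the unit ideal. We shall modify a morphism near $P=0$ while leaving it unchanged on $Q=0$.

**Lemma 3.2.** *Let $c$ be a curve of degree $e$ over $R$. There is an integer $n$, depending only on $c$ and $F$, with the following property.*

*Let $\sigma:R\to A/P^n$ be a homomorphism of $K$-algebras, and let $f$ be a solution with $f\equiv\sigma c(1,0) \bmod P^n$. Choose a lift of $\sigma c$ of the form*
$$\tilde c(u,v)=f\,u^e+Q\sum_{j=1}^e c_j\,u^{e-j}v^j,\qquad c_j\in A^{m+1}.$$
*Then for all small $s\in K^\times$ there is a solution*
$$f_s=\tilde c(P,s)+sP^{e+1}Q\,y_s, \tag{2}$$
*where $y_s\in A^{m+1}$ stays bounded as $s\to0$.*

*Proof.* Choose $a\geq 1$ such that $u^a$ lies in the ideal generated by the coordinates of $c$, and put $n=2ha+e+1$. A lift $\tilde c$ of the stated form exists because $Q$ is invertible modulo $P^n$.

First regard $s$ as an indeterminate, and put $f^\sharp=\tilde c(P,s)\in A[s]^{m+1}$. Modulo $s$, and also modulo $Q$, this vector equals $P^ef$. Modulo $P^n$ it is a specialization of $\sigma c$. Consequently
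$$F(f^\sharp)\equiv0\mod sP^nQ. \tag{3}$$

Let $\mathfrak a\subset A[s]$ be the ideal generated by the coordinates of $f^\sharp$. We have $P^a\in\mathfrak a+(P^n)$. We also have $P^e\in\mathfrak a+(s)$, because the coordinates of $f$ generate $A$. Since $n-a\ge e$, it follows that
$$P^a(1-s\beta)\in\mathfrak a\qquad\text{for some }\beta\in A[s].$$

Now specialize $s$ to a small element of $K^\times$. Then $1-s\beta$ is a unit. So $P^a$ is a combination of the coordinates of $f^\sharp$, with coefficients bounded independently of $s$.

After multiplying $f^\sharp$ by a fixed constant, we may suppose that its coordinates lie in $A^\circ$. The ideal of $A^\circ$ which they generate contains $t=\mu P^a$, for a constant $\mu\neq0$ independent of $s$. By (3),
$$F(f^\sharp)\equiv 0 \mod (\kappa t^h)^2\cdot \mu's\,P^{e+1}Q\,A^\circ,$$
where the constant $\mu'$ is also independent of $s$. For small $s$ the element $\mu'sP^{e+1}Q$ has norm less than $1$. Lemma A.1 then gives a vector $f_s$ of the form (2) with $F(f_s)=0$, whose coordinates generate the same ideal as those of $f^\sharp$.

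This ideal contains $P^a$. Modulo $P$ we have $f_s=s^e\sigma c(0,1)$, whose coordinates generate $A/P$. Hence the coordinates of $f_s$ have no common zero. ∎

Formula (2) has four consequences.

- The morphisms $f_s$ and $f$ agree on $Q=0$.
- As $s\to0$, the morphism $f_s$ tends to $f$ uniformly on compact subsets of $\{P\neq0\}$.
- We have $s^{-e}f_s\equiv\sigma c(0,1) \bmod P$.
- On the tube $|P|\le|s|$ we have
$$s^{-e}f_s=\tilde c(P/s,1)+O(|s|). \tag{4}$$

### 3.2. Chains

Let $W\subset\mathbb A^d$ be a smooth hypersurface with equation $P$, and let $K[W]$ be its coordinate ring. By smoothness there is a ring section $\sigma$ from $K[W]$ to the $P$-adic completion of $K[z]$. Let $Q\in A$ be invertible modulo $P$.

**Corollary 3.3.** *Suppose given a chain over $K[W]$ from $x$ to $y$, and an integer $n'\geq1$. There is an integer $n$ with the following property. For every solution $f\equiv\sigma x \bmod P^n$ there is a solution $f'\equiv\sigma y \bmod P^{n'}$ which defines the same morphism on $Q=0$. It can be chosen arbitrarily close to $f$ on a given compact subset of $\mathbb B\smallsetminus W$.*

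*Proof.* For a single curve, apply Lemma 3.2 with $P^{n'}$ in place of $P$. In general use induction on the length. The exponents are chosen starting from the end of the chain, and the parameters $s$ starting from its beginning. ∎

### 3.3. A stratification

Suppose now that $X$ is rationally chain connected, and fix a vector $x_0\in K^{m+1}$ representing a point of $X$.

Call *model of dimension $l$* a smooth irreducible closed hypersurface of $\mathbb A^{l+1}$ whose equation is monic in $z_1$. By Lemma B.1, every integral variety of dimension $l$ contains a dense open subset isomorphic to a model.

**Lemma 3.4.** *There are reduced closed subvarieties $X=Z_0\supset Z_1\supset\dots\supset Z_N=\emptyset$ whose strata $S_i=Z_i\smallsetminus Z_{i+1}$ have the following properties.*

*(a) There are a model $W$ of dimension $d-1$, a curve $c$ over $K[W]$, and a chain over $K[W]$ from $x_0$ to $c(1,0)$. The morphism*
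$$W\times\mathbb A^1\to X,\qquad (w,t)\mapsto c(w;t,1)$$
*has finite non-empty fibres over $S_0$.*

*(b) For $1\le i<N$ there are a model $S'$ of some dimension $l\le d-1$ and a chain over $K[S']$ from $x_0$ to a vector $y$. This vector defines a morphism from $S'$ to the $l$-dimensional part of the smooth locus of $Z_i$, which is finite and surjective over $S_i$. There are also vectors $e_1,\dots,e_{d-l}\in K[S']^{m+1}$, tangent at $y$ to the cone over $X$, which everywhere give a basis of the normal space of $Z_i$ in $X$.*

*Proof.* Since $X$ is uniruled, there is a curve $c$ over a function field of transcendence degree $d-1$ which dominates $X$. Over a finite extension of this field there is a chain from $x_0$ to a multiple of $c(1,0)$. Rescale $c$ and spread these data out over a model $W$. A dense open set $S_0$ then satisfies (a).

Suppose that $Z_i$ is non-empty, with $i\geq1$. Choose an irreducible component, and join $x_0$ to its generic point by a chain defined over a finite extension of its function field. Choose the $e_j$ over that extension and spread everything out over a model $S'$. For $S_i$ take a dense open subset of the component which meets no other component, and over which $y$ is finite and surjective. The process stops by noetherianity. ∎

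The maps in (a) and (b) may be inseparable.

### 3.4. The construction

**Theorem 3.5.** *If $X$ is rationally chain connected, there is a morphism $g:\mathbb B\to X$ with $\Omega(g)=X$.*

*Proof.* If $d=1$, then $X=\mathbb P^1$ and we take $g(z)=z+s/z$ with $0<|s|<1$. Suppose that $d\geq2$. We prove by descending induction on $i$:

> There is $g:\mathbb B\to X$ with $Z_i\subset\Omega(g)$, which is constant with value $x_0$ on a hyperplane $z_1=a$ with $|a|<1$.

For $i=N$ take the constant map. Let $g$ satisfy the assertion for $i+1$. After dividing by a unit in the variables $z_2,\dots,z_d$, the solution $g$ equals the vector $x_0$ on the hyperplane.

Choose a compact neighbourhood $T_1\subset\Omega(g)$ of $Z_{i+1}$. Then $T_2=Z_i\smallsetminus\operatorname{int}T_1$ is a compact subset of $S_i$. We must reach $T_2$ without losing $T_1$.

*Step 1: placing the hypersurface.* If $i=0$, take $W$ and $c$ as in (a). If $i\ge1$, take $S'$ as in (b) and put $W=S'\times\mathbb A^{d-1-l}$. Let $P$ be the equation of $W$, monic of degree $\nu$ in $z_1$.

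By rescaling first $z_2,\dots,z_d$ and then $z_1$, we can put any given compact subset of $W$ inside $\mathring{\mathbb B}$ and arrange that $\|P-z_1^\nu\|<1$. We use this freedom as follows.

- If $i\geq1$, we put $y^{-1}(T_2)\times\{0\}$ inside $\mathring{\mathbb B}$.
- If $i=0$, we also rescale the variable $v$ of $c$. By Proposition 1.3 we can then ensure that $T_2\subset\Omega(c|_Y)$, where $Y=(W\cap\mathring{\mathbb B})\times\{|t|<1\}$.

There is $r<1$ with $|z_1|\le r$ on $W\cap\mathbb B$. Choose $a'$ with $r<|a'|<1$ and put $Q=z_1-a'$. It is invertible modulo $P$.

*Step 2: making the map constant along $W$.* For $n\geq1$ put
$$f(z)=g\bigl(a+P(z)^n\,Q(z),\,z_2,\dots,z_d\bigr).$$
Then $f\equiv x_0 \bmod P^nQ$. The substitution is a finite surjection of $\mathbb B$ to itself. Its first coordinate reduces to a power of $z_1$, so the preimage of $\mathring{\mathbb B}$ is $\mathring{\mathbb B}$. Hence $T_1\subset\Omega(f)$.

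Since $f$ is constant on $W\cap\mathbb B$ and $\dim W\ge1$, no point of $W\cap\mathring{\mathbb B}$ is isolated in its fibre. Apply Proposition 1.3 on $\mathring{\mathbb B}\smallsetminus W$. It shows that the inclusion $T_1\subset\Omega(f)$ survives every change of $f$ which is small enough on a certain compact subset of $\mathbb B\smallsetminus W$. All the changes below will be of this kind, and they will keep the value $x_0$ on $Q=0$. It remains to reach $T_2$.

*Step 3: the open stratum.* Suppose that $i=0$. Take $n$ large and apply Corollary 3.3 to the chain in (a). We may then apply Lemma 3.2 to $c$, and obtain solutions $f_s$.

Choose a polynomial vector field $\xi$ with $\xi(P)\equiv1 \bmod P$, and put
$$j_s(w,t)=w+st\,\xi(w).$$
For small $s$ this is an étale morphism $Y\to\mathring{\mathbb B}$, and $P\circ j_s=st+O(|s|^2)$. By (4),
$$s^{-e}f_s(j_s(w,t))=c(w;t,1)+O(|s|)$$
uniformly on $Y$. Proposition 1.3 gives $T_2\subset\Omega(f_s\circ j_s)\subset\Omega(f_s)$ for small $s$.

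*Step 4: the other strata.* Suppose that $i\ge1$. Take $n$ large and apply Corollary 3.3 with $n'=2$. We get a solution $f'\equiv\sigma y \bmod P^2$.

Let $\Sigma=(S'\times\{0\})\cap\mathbb B$. It is smooth, with equations
$$\pi_1=P,\quad \pi_2=z_{l+2},\quad\dots,\quad\pi_{d-l}=z_d .$$
On the first infinitesimal neighbourhood of $W$, the morphism $f'$ factors through $y:S'\to Z_i$. So its differential along $\Sigma$ takes values in the tangent spaces of $Z_i$.

The kernel of the Jacobian matrix of $F$ at $f'$ is a direct summand of $A^{m+1}$. It therefore contains vectors $\tilde e_j$ which restrict to $e_j$ on $\Sigma$. The vector $f'+\eta Q\sum_j\pi_j\tilde e_j$ satisfies the equations $F$ up to terms quadratic in the $\eta Q\pi_j$. After clearing constant denominators, Lemma A.1 gives for small $\eta$ a solution
$$f''=f'+\eta\,Q\sum_j\pi_j\bigl(\tilde e_j+O(|\eta|)\bigr).$$

This solution equals $y$ on $\Sigma$. Its differential induces a map from the normal bundle of $\Sigma$ to the pull-back of the normal bundle of $Z_i$. In the bases given by the $\pi_j$ and the $e_j$, this map is $\eta Q(1+O(|\eta|))$, which is invertible for small $\eta$.

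By Nakayama's lemma, $f''^{-1}(Z_i)$ coincides with $\Sigma$ near $\Sigma$. Each point of $y^{-1}(T_2)\times\{0\}$ is thus isolated in its fibre, and $T_2\subset\Omega(f'')$. Finally $f''$ tends to $f'$ as $\eta\to0$, so $T_1$ is still reached. ∎

With Corollary 2.2, this proves part 2 of Theorem A.

## 4. From the special fibre to the generic fibre

The rational curves of $X_k$ need not lift to $X$. We shall lift the morphism of Theorem 3.5 instead. For this we first express its surjectivity by inequalities.

### 4.1. A metric form of surjectivity

**Lemma 4.1.** *Let $g:\mathbb B\to X$ be a morphism over $K$ with $\Omega(g)=X$. There is $\delta\in\,]0,1[$ with the following property. Let $K'$ be a complete algebraically closed extension of $K$, and let $x\in X(K')$. Then there are $z\in\mathring{\mathbb B}(K')$ and $\rho\in|K^\times|\cap[\delta,1[$ such that $g(z)=x$ and*
$$\operatorname{dist}(g(z'),x)\ge\delta\qquad\text{for all } z'\in\mathbb B(K') \text{ with } |z'-z|=\rho .$$

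*Proof.* By Section 1, $X$ is covered by finitely many affinoid domains $U$ which admit a finite surjection $g:V'\to U$ from an affinoid domain $V'\subset\mathring{\mathbb B}$. It suffices to treat one of them.

On $V'$ each coordinate $z_j$ is a root of a monic polynomial $H_j\in\mathcal O(U)[T]$. We may give these polynomials a common degree $n$. Fix $nd+1$ distinct radii in $|K^\times|\cap\,]0,1[$. By (1), we can take them so small that a ball of one of these radii centred in $V'$ lies in $V'$. Let $\rho_0$ be the smallest.

Let $x\in U(K')$, and choose $z\in V'(K')$ above it. One of our radii, say $\rho$, differs from all the numbers $|\alpha-z_j|$, where $1\le j\le d$ and $\alpha$ is a root of $H_j(x,T)$. If $|z'-z|=\rho$, choose $j$ with $|z'_j-z_j|=\rho$. Then
$$|H_j(x,z'_j)|\ge\rho_0^n,\qquad H_j(g(z'),z'_j)=0.$$
So some coefficient of $H_j$ changes by at least $\rho_0^n$ between $x$ and $g(z')$. This condition defines a compact subset of $U\times U$ disjoint from the diagonal. The distance has a positive lower bound there. ∎

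### 4.2. Changing the characteristic

Let $\mathcal X\subset\mathbb P^m_{\mathcal O_C}$ be smooth and projective, with connected generic fibre $X$. Take for $F$ equations of $\mathcal X$, so that $\kappa=1$ in Lemma A.1.

**Proposition 4.2.** *If $X_k$ is rationally chain connected, there is a morphism $f:\mathbb B\to X$ over $C$ with $\Omega(f)=X$.*

*Proof.* Let $C^\flat$ be the tilt of $C$ [Sc, §3]. It is a complete algebraically closed field of characteristic $p$, with the same value group and residue field as $C$. Choose a section $k\to\mathcal O_{C^\flat}$ of the reduction map.

For $\varpi\in\mathfrak m_C$ dividing $p$, we have an identification
$$\mathcal O_C/\varpi=\mathcal O_{C^\flat}/\varpi^\flat,\qquad |\varpi^\flat|=|\varpi|.$$
There are compatible identifications for complete algebraically closed extensions of $C$. They preserve absolute values greater than $|\varpi|$. Choose $|\varpi|$ so close to $1$ that $F$ is congruent modulo $\varpi$ to its reduction $\bar F$, a family of polynomials over $k$.

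Let $K$ be a completed algebraic closure of $k((s))$. Theorem 3.5 for $X_k\otimes K$ gives a solution $g$ of $\bar F$ which reaches every point stably. We take its coordinates in $\mathcal O_K\langle z\rangle$. They generate an ideal containing a constant $t\neq0$. Let $\delta$ be given by Lemma 4.1.

Send $s$ to an element of $\mathfrak m_{C^\flat}$ whose absolute value is close to $1$. This gives a $k$-embedding $\iota:K\to C^\flat$ with $|\iota(a)|=|a|^\lambda$, where $\lambda>0$ is as small as we wish. Choose it so that
$$\theta:=|\varpi|\,|t|^{-2h\lambda}<\delta^\lambda .$$

Put $g^\flat=\iota(g)$. Lift its class modulo $\varpi^\flat$ to a vector $\tilde g$ over $\mathcal O_C\langle z\rangle$. Then $F(\tilde g)\equiv0 \bmod\varpi$. The ideal generated by the coordinates of $\tilde g$ contains a constant $\tilde t$ with $|\tilde t|=|t|^\lambda$, because $|t|^\lambda>|\varpi|$. Since $\theta<1$, Lemma A.1 gives a solution
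$$f\equiv\tilde g\mod \varpi/\tilde t^{\,h}.$$

Let $C'$ be a complete algebraically closed extension of $C$, and let $x\in X(C')$ be represented by a vector of norm $1$. Since $X_k$ is smooth, the class of this vector modulo $\varpi$ lifts to a zero $x^\flat$ of $\bar F$ over $\mathcal O_{C'^\flat}$.

Let $z\in\mathbb B(C')$ and $z^\flat\in\mathbb B(C'^\flat)$ be congruent. The vectors $f(z)$ and $g^\flat(z^\flat)$ are then congruent modulo $\varpi/\tilde t^{\,h}$, and have the same norm, which is at least $|\tilde t|$. It follows that
$$\max\{\operatorname{dist}(f(z),x),\theta\}=\max\{\operatorname{dist}(g^\flat(z^\flat),x^\flat),\theta\}. \tag{5}$$

Apply Lemma 4.1 to $x^\flat$, and use (5). We obtain $z\in\mathring{\mathbb B}(C')$ and $\rho\in|C^\times|\cap[\delta^\lambda,1[$ such that
$$\operatorname{dist}(f(z),x)\le\theta,\qquad \operatorname{dist}(f(z'),x)\ge\delta^\lambda>\theta\quad\text{whenever }|z'-z|=\rho.$$

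Let $V$ be the closed ball of radius $\rho$ about $z$. Let $U=\{\operatorname{dist}(\cdot,x)\le\theta\}$, which is a closed polydisc because $\mathcal X$ is smooth. The affinoid $V\cap f^{-1}(U)$ contains $z$, and all its $C'$-points satisfy $|z'-z|<\rho$. By the maximum principle it lies in the open ball of radius $\rho$. So $(V,U)$ is a good pair over $C'$, and the fibre of $x$ has a point of local dimension $0$.

Every point of the Berkovich space $X$ comes from some $C'$-point, and local dimension is invariant under extension of the ground field. Hence $\Omega(f)=X$. ∎

### 4.3. Proof of Theorem A

Part 2 was proved in Section 3. In part 1, the implication (iii) $\Rightarrow$ (i) follows from Proposition 4.2 and Corollary 2.2, and (i) $\Rightarrow$ (ii) is trivial.

Assume (ii). Any algebraically closed extension $k'$ of $k$ is the residue field of a complete algebraically closed extension $C'$ of $C$. Surjectivity persists over $C'$, and a non-empty fibre over a $C'$-point has a $C'$-point. Two points of $X_k(k')$ therefore lift to $X(C')$, and then to the open ball. The two lifts lie on a closed disc $D$ in an affine line.

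The morphism $D\to X_{C'}$ extends to a semistable formal model of $D$ [BL]. The special fibre of this model is connected, and its components are rational curves. Their images give a chain joining the two points. This proves (iii). ∎

## 5. Étale coverings of flag varieties

Let $K=C$, and let $X$ be a projective homogeneous space under a semisimple group $G$. Embed $X$ equivariantly in $\mathbb P^m$, and measure elements of $G$ by their matrices.

### 5.1. Big cells

Fix $o\in X(C)$. Let $N$ be the unipotent radical of a parabolic subgroup opposite to the stabilizer of $o$. The product of the root subgroups gives an isomorphism of $\mathcal O_C$-schemes $u:\mathbb A^d\to N$ with $u(0)=1$. Thus $u(\mathbb B)$ is a subgroup of $N$, and $u(\mathring{\mathbb B})$ is the kernel of its reduction map.

The translates of the big cell $N\cdot o\simeq N$ cover $X$. A suitable one-parameter subgroup of $G$ fixes $o$ and contracts $N$ to $1$. Hence the translates of $u(\mathring{\mathbb B})\cdot o$ by $G(C)$ already cover the analytic space $X$.

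By compactness there is a finite family $\mathcal U$ of connected affinoid domains whose interiors cover $X$, each contained in one of these translates.

### 5.2. Making a map finite over one domain

**Lemma 5.1.** *Let $f:\mathbb B\to X$ be unramified. Let $U\in\mathcal U$, $r<1$ and $\varepsilon>0$. There are $r'\in|C^\times|\cap\,]r,1[$ and a morphism $\gamma:\mathbb B\to G$ such that:*

1. *$\|\gamma-1\|\le\varepsilon$ on $\mathbb B(r)$;*
2. *$\gamma f$ is unramified on $\mathbb B$;*
3. *$(\gamma f)^{-1}(U)\cap\mathbb B(r')$ lies in finitely many open balls of radius $r'$ contained in $\mathbb B(r')$.*

*Proof.* After a translation we may assume that $U\subset u(\mathring{\mathbb B})\cdot o$. For a power $q$ of $p$ and $\ell\in\mathrm{GL}_d(\mathcal O_C)$, put
$$\gamma(z)=u\bigl(\ell(z^q/p)\bigr)^{-1}.$$
On $\mathbb B$, the matrices $\gamma^{\pm1}$ are bounded independently of $q$ and $\ell$, and $\partial_i\gamma=O(|q|)$. Moreover
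$$(\gamma f,\ \partial_i(\gamma f))=\gamma\cdot(f,\ \partial_if+\gamma^{-1}(\partial_i\gamma) f).$$
So conditions 1 and 2 hold for all large $q$, uniformly in $\ell$. Fix such a $q$ for which $r'=|p|^{1/q}>r$. Then $\zeta=z/p^{1/q}$ identifies $\mathbb B(r')$ with the unit ball, and $\gamma=u(\ell\zeta^q)^{-1}$.

It remains to choose $\ell$. Consider the affinoid domain
$$V=\mathbb B(r')\cap f^{-1}(u(\mathbb B)\cdot o),$$
and write $f=u(w)\cdot o$ on it, with $w:V\to\mathbb B$. The canonical reduction of $V$ has dimension at most $d$. The reductions of $(\zeta,w)$ at points of $V$ therefore lie in a closed subset $\Sigma\subset\mathbb A^{2d}_k$ of dimension at most $d$, which does not depend on $\ell$.

Let $z\in\mathbb B(r')$ satisfy $\gamma(z)f(z)\in U$. Then $f(z)\in u(\ell\zeta^q)\,u(\mathring{\mathbb B})\cdot o$. Hence $z\in V$, and $\bar w=\bar\ell\,\bar\zeta^q$ after reduction.

We now count dimensions as in Kleiman's transversality theorem. The variety
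$$\{(\bar\zeta,\bar w,\bar\ell)\in\Sigma\times\mathrm{GL}_{d,k}\ :\ \bar\zeta\ne0,\ \bar w=\bar\ell\,\bar\zeta^q\}$$
has fibres of dimension at most $d^2-d$ over $\Sigma$. Its dimension is thus at most $d^2$, and its fibre over a general $\bar\ell$ is finite. For $\ell$ lifting such an element, $\bar\zeta$ is confined to a finite set of closed points. This is condition 3. ∎

### 5.3. Passage to the limit

**Theorem 5.2.** *Every unramified morphism $f_0:\mathbb B\to X$ can be approximated, uniformly on any given smaller ball, by étale coverings $\mathring{\mathbb B}\to X$.*

Taking $f_0(z)=u(z)\cdot o$ gives Theorem B.

*Proof.* Choose a sequence $U_1,U_2,\dots$ in which each member of $\mathcal U$ occurs infinitely often. Apply Lemma 5.1 repeatedly. We obtain radii $r_0<r_1<\cdots$ tending to $1$ and unramified morphisms $f_n=\gamma_nf_{n-1}$. Here $\|\gamma_n-1\|\le\varepsilon_n$ on $\mathbb B(r_{n-1})$, and
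$$V_n=f_n^{-1}(U_n)\cap\mathbb B(r_n)$$
lies in the topological interior of $\mathbb B(r_n)$.

We choose the $\varepsilon_n<1$ decreasing to $0$, subject to one condition. Multiplying $f_n$ by any $\gamma$ with $\|\gamma-1\|\le\varepsilon_{n+1}$ on $\mathbb B(r_n)$ must keep it unramified on $\mathbb B(r_n)$ and leave $V_n$ unchanged. This holds for small $\varepsilon_{n+1}$, by the formula for the differential in the last proof and by (1).

The product
$$f=\cdots\gamma_3\gamma_2\gamma_1f_0$$
converges on $\mathring{\mathbb B}$. The morphism $f$ is étale, and $f^{-1}(U_n)\cap\mathbb B(r_n)=V_n$ for all $n\geq1$. By choosing $r_0$ and $\varepsilon_1$ we can make $f$ approximate $f_0$ as required.

Fix $U\in\mathcal U$. The sets $V_n$ with $U_n=U$ form an increasing sequence with union $f^{-1}(U)$. Each is compact and open in $f^{-1}(U)$. By Lemma 1.2, each is empty or finite étale and surjective over $U$. Their successive differences exhibit $f^{-1}(U)$ as a disjoint union of finite étale covers of $U$.

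Thus $f$ is an étale covering. Its image is open, closed and non-empty, so it is $X$. ∎

## 6. An obstruction to the existence of a covering

We keep $K=C$.

### 6.1. Bounded sections of negative line bundles

**Lemma 6.1.** *Let $\Gamma$ be a smooth connected projective curve, $M$ an ample line bundle on it, and $Y\to\Gamma$ an étale covering. Let $\sigma$ be a section of $M^{-1}$ over $Y$. Suppose that the function $\sigma^ns$ is bounded for all $n\geq1$ and all $s\in H^0(\Gamma,M^n)$. Then $\sigma=0$.*

*Proof.* Call a subset of $\Gamma$ *small* if it lies in an open set over which $Y$ is a disjoint union of finite étale covers.

A point $x$ has a basis of neighbourhoods of the form $\{|a_j|\le|a_0|\text{ for all }j\}$. Here the $a_j$ are finitely many sections of a power of $M$ without common zero, and $|a_j(x)|<|a_0(x)|$ for $j\ne0$. By compactness we find finitely many such families $(a_{\alpha,j})_j$ and a number $R>1$ in $|C^\times|$ with two properties:

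- each set $\{|a_{\alpha,j}|\le R|a_{\alpha,0}|\text{ for all }j\}$ is small;
- the sets $\{R|a_{\alpha,j}|<|a_{\alpha,0}|\text{ for all }j\neq0\}$ cover $\Gamma$.

Form all the products $s_J=\prod_\alpha a_{\alpha,J(\alpha)}$. They are sections of one power $M^n$ and have no common zero. Consider the affinoid domains
$$U_J=\{|s_{J'}|\le R|s_J|\text{ for all }J'\}.$$
On $U_J$ we have $|a_{\alpha,j}|\le R|a_{\alpha,J(\alpha)}|$ for all $\alpha$ and $j$. If $U_J$ is non-empty, the second property forces $J(\alpha)=0$ for some $\alpha$. The first then shows that $U_J$ is small.

Suppose that $\mu=\sup_Y\max_J|\sigma^ns_J|$ is positive. Choose $y\in Y$ at which the maximum exceeds $\mu/R$, and let $J$ attain it. Then $y$ lies in an affinoid piece $V$ of the preimage of $U_J$, finite étale over $U_J$.

The function $|\sigma^ns_J|$ attains its maximum on $V$ at a point $y'$ of the Shilov boundary. The part of $V$ where all $|s_{J'}/s_J|$ are less than $R$ is open in $Y$. It has no boundary, so it does not contain $y'$. Hence $|s_{J'}/s_J|(y')=R$ for some $J'$. This gives $|\sigma^ns_{J'}|(y')>\mu$, a contradiction. ∎

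### 6.2. Tensors on the ball

**Theorem 6.2.** *Let $f:\mathring{\mathbb B}\to X$ be an étale covering. Every invertible subsheaf $L$ of $(\Omega^1_X)^{\otimes n}$ satisfies $\dim H^0(X,L)\le1$.*

Taking for $L$ the powers of the canonical bundle gives Theorem C.

*Proof.* We first check that a global tensor $s$ pulls back to a tensor with bounded coefficients in the basis of products of the $dz_i$. This is the non-archimedean lemma on the logarithmic derivative; compare [CR].

Let $|\cdot|_r$ be the Gauss norm of radius $r<1$. Its image under $f$ lies in one of the finitely many charts $\{|x_j/x_i|\le1\text{ for all }j\}$. There $s$ is a fixed polynomial expression in the affine coordinates and their differentials. A meromorphic function $\phi$ satisfies $|\partial_i\phi|_r\le r^{-1}|\phi|_r$. The coefficients of $f^*s$ therefore have norm $O(r^{-n})$ on $\mathbb B(r)$. Letting $r$ tend to $1$ shows that they are bounded.

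Suppose now that $s_0,s_1$ are independent sections of $L$. Choose a smooth connected projective curve $\Gamma$ mapping to $X$ so that the tensor $s_0$ does not vanish identically along it and $\phi=s_1/s_0$ is non-constant on it. Then $M=\phi^*\mathcal O_{\mathbb P^1}(1)$ is ample, and $Y=\Gamma\times_X\mathring{\mathbb B}$ is a surjective étale covering of $\Gamma$.

As $f$ is étale, some coefficient $b_0$ of $f^*s_0$ does not vanish identically on $Y$. The corresponding coefficient of $f^*s_1$ is $b_1=\phi b_0$. So $(b_0,b_1)$ is a non-zero bounded section of $M^{-1}\subset\mathcal O^2$ over $Y$. Since $\Gamma$ is compact, it satisfies the hypothesis of Lemma 6.1. This is a contradiction. ∎

## 7. Some applications

By Theorem A, whether a variety with good reduction is an étale image of the ball depends only on its special fibre. For surfaces we use the following consequence of the decomposition of the diagonal [BS]. On a smooth projective rationally chain connected surface, the second $\ell$-adic cohomology group is spanned by divisor classes. In other words, the surface is supersingular.

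### 7.1. Fermat surfaces

**Corollary 7.1.** *Let $n\geq4$ be prime to $p$. Let $X\subset\mathbb P^3_C$ be defined by a form over $\mathcal O_C$ which reduces to $x_0^n+x_1^n+x_2^n+x_3^n$. There is a surjective étale morphism $\mathring{\mathbb B}^2\to X$ if and only if $p^\nu\equiv-1 \bmod n$ for some $\nu$. If $n\geq5$, no such morphism is an étale covering.*

*Proof.* Shioda and Katsura [SK] proved that three conditions on the Fermat surface of degree $n\ge4$ in characteristic $p$ are equivalent: it is unirational, it is supersingular, and $-1$ is a power of $p$ modulo $n$. They are therefore equivalent to rational chain connectedness, and Theorem A applies. For $n\ge5$ the canonical bundle of $X$ is ample, and Theorem C applies. ∎

### 7.2. K3 surfaces

**Corollary 7.2.** *Let $X$ be a K3 surface with a smooth projective model over $\mathcal O_C$. If $X$ is an étale image of $\mathring{\mathbb B}^2$, its reduction is supersingular. If its reduction is unirational, $X$ is such an image. For $p=2$, it is such an image if and only if its reduction is supersingular.*

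*Proof.* The first two assertions follow from Theorem A. In characteristic $2$, supersingular K3 surfaces are unirational [RS]. ∎

Supersingular K3 surfaces are conjectured to be unirational in every characteristic, and the preprint [Zo] treats Artin invariant at most $9$. The conjecture would extend the last assertion to all $p$.

## Appendix A. Newton's lemma on a cone

We use the notation of §1.1. The following is a form of the Tougeron–Elkik lemma [El]. It matters in Section 3 that $t$ need not be a constant.

**Lemma A.1.** *There are an integer $h\ge1$ and a non-zero $\kappa\in\mathcal O_K$, depending only on $F$, with the following property.*

*Let $f\in(A^\circ)^{m+1}$, let $t\in\sum f_iA^\circ$, and put $\tau=\kappa t^h$. Let $\mathfrak b\subset A^\circ$ be generated by finitely many elements of norm less than $1$. If $F(f)\equiv0 \bmod\tau^2\mathfrak b$, there is $f'\equiv f \bmod\tau\mathfrak b$ with $F(f')=0$. The coordinates of $f$ and those of $f'$ generate the same ideal.*

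*If $F$ defines a smooth subscheme of $\mathbb P^m_{\mathcal O_K}$, one can take $\kappa=1$.*

*Proof.* Put $S=\mathcal O_K[x_0,\dots,x_m]$ and $I=(F)$, and let $J$ be the Jacobian matrix of $F$. The cone over $X$ is smooth where $x_i\neq0$. There the conormal map $I/I^2\to(S/I)^{m+1}$ has a retraction. Clearing denominators, we find $\kappa$, an integer $N\ge1$ and vectors $v_i\in I S^{m+1}$ such that
$$Jv_i\equiv\kappa x_i^NF\mod I^2\qquad(0\le i\le m).$$
If the subscheme is smooth over $\mathcal O_K$, only powers of $x_i$ need to be cleared, so $\kappa=1$. Put $h=(m+1)N$.

We may assume that $t\neq0$. Write $t^h=\sum w_if_i^N$ with $w_i\in A^\circ$, and put
$$y=\tau^{-1}\sum_i w_i\,v_i(f).$$
The coordinates of $y$ lie in $\tau\mathfrak b$, and $J(f)y\equiv F(f) \bmod\tau^3\mathfrak b^2$. Taylor's formula gives
$$F(f-y)\equiv0\mod\tau^2\mathfrak b^2 .$$

Since $\tau\in\sum f_iA^\circ$, the vector $f-y$ is obtained from $f$ by a matrix congruent to $1$ modulo $\mathfrak b$. Its coordinates therefore generate the same ideal, which still contains $t$. Repeat with $\mathfrak b^2,\mathfrak b^4,\dots$. The corrections form a convergent series whose sum has coordinates in $\tau\mathfrak b$, and the limit $f'$ has the required properties. ∎

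## Appendix B. Smooth closed hypersurfaces

**Lemma B.1.** *Every integral $K$-variety $Z$ of dimension $l$ has a dense open subset isomorphic to a smooth closed hypersurface of $\mathbb A^{l+1}$, with equation monic in $z_1$.*

*Proof.* The function field of $Z$ is finite and separable over a subfield $K(z')$, where $z'=(z_2,\dots,z_{l+1})$. Let $y\neq0$ be a primitive element. After shrinking $Z$, we may write its coordinate ring as
$$K[z',1/D][y]/(M),$$
with $D\in K[z']$ and $M$ monic. We may also assume that $Z$ is smooth and that $y$ is invertible on it.

Replacing $y$ by $D^Ny$ for large $N$, we get
$$M=y^n+D(a_1y^{n-1}+\dots+a_n),\qquad a_i\in K[z'].$$
Consider the closed hypersurface
$$1+D(a_1z_1+\dots+a_nz_1^n)=0.$$
Both $D$ and $z_1$ are invertible on it, so $z_1=1/y$ identifies it with $Z$. After a general linear change of coordinates, its equation is a constant multiple of a polynomial monic in $z_1$. ∎
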